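\documentclass[a4paper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\RS}{\mathrm{RS}}

\title{The hard-core model on random regular graphs beyond condensation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the hard-core model on a random $K$-regular graph. Its free energy is known explicitly below the condensation transition, and its densest packing is known for $K\ge20$. We solve the glass phase that lies between these two regimes, for all sufficiently large $K$. We prove that the one-step replica symmetry breaking formula gives the exact free energy at every chemical potential, as Barbier, Krzakala, Zdeborov\'a and Zhang predicted. This determines the exponential number of independent sets at every density below the maximal one. It also shows that, throughout the glass phase, subexponentially many clusters carry the Gibbs measure.
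\end{abstract}

In how many ways can a given number of particles be placed on a random graph so that no two are adjacent? Such a placement is called a packing, or an independent set. We identify a packing $\sigma$ of a graph $G$ on $N$ vertices with its occupation numbers $\sigma_v\in\{0,1\}$. The hard-core model at chemical potential $\mu$ gives it the probability
\begin{equation}
\frac{\lambda^{|\sigma|}}{Z},\qquad Z=\sum_{\sigma\text{ packing}}\lambda^{|\sigma|},\qquad \lambda=e^\mu .
\end{equation}
For a uniformly random $K$-regular graph, the question amounts to finding the limit of $N^{-1}\log Z$ for every $\mu$. We call this limit the free energy, omitting the customary minus sign.

In statistical physics the answer comes from the cavity method \cite{Monasson,MP,RBMM,KMRSZ,ZZZ}. The replica symmetric (RS) solution should hold up to a condensation point $\mu_c$, beyond which replica symmetry is broken. Barbier, Krzakala, Zdeborov\'a and Zhang \cite{BKZZ} tested the stability of the solution with one step of replica symmetry breaking (1RSB) at $\mu=\infty$. They conjectured that it gives the density $\rho_s$ of the densest packing for $K\ge20$. They also made the stronger prediction that, for these degrees, the 1RSB solution is exact at every $\mu$.

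In mathematics the two ends of this picture are now established. Ding, Sly and Sun \cite{DSS} proved the formula for $\rho_s$ at large $K$. Cs\'oka and Harangi \cite{CH} recently proved it for all $K\ge20$, and it fails for $3\le K\le19$ \cite{Harangi}. At the other end, after second moment results such as \cite{BST,GH}, Chen, Wang and Zhang \cite{CWZ} showed that for every $K\ge3$ there is a threshold $\mu_c$ such that the RS free energy is exact below $\mu_c$ and strictly too large above it. For $\mu_c<\mu<\infty$ the 1RSB formula is known to be an upper bound \cite{LO}. There is also a general variational formula for the free energy \cite{CP}, and formulas with arbitrarily many levels of symmetry breaking have been proved for diluted spin glasses \cite{OpenAI,Panchenko}. These do not say how many levels are needed. The closest result to ours is that of Sly, Sun and Zhang \cite{SSZ}, who proved the 1RSB formula for the number of solutions of random regular NAE-SAT.

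The main contribution of this paper is a proof that, for large $K$, the 1RSB free energy is exact at every $\mu$. The required degree does not depend on $\mu$. The proofs in \cite{DSS,CH,SSZ} encode a cluster by its exactly frozen variables. At finite $\mu$ there are none, because any particle can be removed. We therefore work directly with the partition functions of the clusters. A second contribution is the resulting description of the condensed phase, including the entropy at all densities.

Section~\ref{sec:results} states the results. Section~\ref{sec:clusters} constructs the clusters. Section~\ref{sec:stability} proves two estimates that play the roles of the type-I and type-II stability tests of \cite{BKZZ}. Section~\ref{sec:complexity} counts the clusters and completes the proofs. Weighting each cluster by a power of its partition function is Monasson's idea \cite{Monasson}. Computing two moments of this weighted count by local rewiring and a contraction is the plan of \cite{SSZ}, and rewiring also produces the distributional equation of \cite{CH}. The new ingredients are the two estimates of Section~\ref{sec:stability}, which need no encoding of the clusters and hold however large $\mu$ is.

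\section{The free energy and the number of packings}
\label{sec:results}

Throughout, $K$ exceeds a large absolute constant, and
\begin{equation}
L=\log K,\qquad \ell=\frac{NL}{K},\qquad \theta=\frac{1.9L}{K},\qquad \eps=10^{-50}.
\end{equation}
The symbol $o(1)$ refers to $N\to\infty$ with all else fixed, and ``bounded'' means bounded independently of $N$. We write $o_K(1)$ for a term that vanishes when first $N\to\infty$ and then $K\to\infty$, uniformly in the other parameters.

We use the configuration model, in which $K$ half-edges per vertex are matched uniformly at random. A vertex with a loop cannot be occupied. The graph is simple with probability bounded away from zero, so statements holding with high probability pass to uniform simple graphs \cite{Wormald}. Switching two edges changes $\log Z$ by at most $4\log(1+\lambda)$. Azuma's inequality for matchings \cite[Theorem 2.19]{Wormald} therefore gives
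\begin{equation}
\label{eq:conc}
\mathbb P\big(|\log Z-\E\log Z|\ge tN\big)\le 2e^{-ct^2N},\qquad c=c(K,\mu)>0 .
\end{equation}

\subsection{Replica symmetric result}
\label{sec:RS}

Let $\pi\in(0,1)$ solve $\pi=\lambda(1-\pi)^K$, and put
\begin{equation}
\phi_\RS(\mu)=\log(1+\pi)-\frac K2\log(1-\pi^2),\qquad
\rho_\RS(\mu)=\phi_\RS'(\mu)=\frac{\pi}{1+\pi}.
\end{equation}
The expected number of packings of density $\rho$ is $e^{Ns_\RS(\rho)+o(N)}$, where $s_\RS=\frac K2H(\eta_1)-(K-1)H(\nu_1)$. Here $H$ is entropy, $\nu_1=(1-\rho,\rho)$ is the law of a spin, and $\eta_1=(1-2\rho,\rho,\rho)$ is the law of the two spins on an edge. The maximum of $s_\RS(\rho)+\mu\rho$ is $\phi_\RS$, attained at $\rho_\RS$. Bounds of the following kind are known \cite{BST,GH}, and we include a short proof.

\begin{lemma}
\label{lem:RS}
If $\rho=\rho_\RS(\mu)$ satisfies $K\rho\le2(1-\rho)^2(\log(1/\rho)-1)$, then $N^{-1}\log Z\to\phi_\RS(\mu)$ in probability.
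\end{lemma}

\begin{proof}
Consider pairs $(\sigma,\tau)$ of packings of density $\rho$ with joint vertex law $\nu$, joint edge law $\eta$ and overlap $q=\nu(1,1)$. Their expected number has exponent $2s_\RS-\frac K2D_e+(K-1)D_v$. Here $D_v$ and $D_e$ are the relative entropies of $\nu$ and $\eta$ with respect to $\nu_1^{\otimes2}$ and $\eta_1^{\otimes2}$. The density of $\nu$ with respect to $\nu_1^{\otimes2}$ is
\[
g=1+\frac{(q-\rho^2)(\sigma_v-\rho)(\tau_v-\rho)}{\rho^2(1-\rho)^2}.
\]
Test the variational formula for $D_e$ with the sum of $\log g$ over the two ends of the edge. This gives $D_e\ge2D_v-(q-\rho^2)^2/(1-\rho)^4$. Moreover $D_v\ge\rho^2h(q/\rho^2)$, where $h(t)=t\log t-t+1$. Since $h(t)/(t-1)^2$ decreases and $q\le\rho$,
\[
D_v\ge(q-\rho^2)^2\,\frac{\log(1/\rho)-1}{\rho(1-\rho)^2}\ge\frac K2\,\frac{(q-\rho^2)^2}{(1-\rho)^4}.
\]
So the exponent is at most $2s_\RS$. By the Paley--Zygmund inequality, $Z\ge e^{N\phi_\RS-o(N)}$ with probability $e^{-o(N)}$. As in Frieze's argument \cite{Frieze}, (\ref{eq:conc}) raises this probability to $1-o(1)$. Markov's inequality gives the upper bound.
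\end{proof}

The condition holds up to $\rho=(2-o_K(1))L/K$. Since $\pi\le\lambda e^{-K\pi}$, it holds in particular for all $\mu\le(1-\eps/4)L$.

\subsection{1RSB: exact result at every chemical potential}

Let $0<m\le1$, and let $x_1,\dots,x_K$ be independent with a law $P$ that has compact support in $(0,1)$. The 1RSB functional is
\begin{gather}
\Phi(m,P)=\frac1m\log\E\,\zeta_V^m-\frac K{2m}\log\E\,\zeta_E^m,\\
\zeta_V=1+\lambda\prod_{i=1}^K(1-x_i),\qquad \zeta_E=1-x_1x_2 .\notag
\end{gather}
Writing $P(f)=\int f\,dP$, the 1RSB cavity equation reads
\begin{equation}
\label{eq:fp}
P(f)=\frac{\E[(1+R)^mf(\hat x)]}{\E(1+R)^m}\quad\text{for all continuous }f,\qquad
R=\lambda\prod_{i=1}^{K-1}(1-x_i),\quad \hat x=\frac R{1+R}.
\end{equation}
We will use the identity
\begin{equation}
\label{eq:factor}
\zeta_V(x_1,\dots,x_K)=(1+R)\,\zeta_E(\hat x,x_K).
\end{equation}
Lelarge and Oulamara proved that, for all such $m$ and $P$,
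\begin{equation}
\label{eq:upper}
\limsup_{N\to\infty}N^{-1}\E\log Z\le\Phi(m,P).
\end{equation}
This is \cite[Theorem 2 and Section 3.2]{LO} with a deterministic law $P$, after the edge penalty there is sent to infinity. The case $m=1$ follows by continuity. We show that this bound is attained.

\begin{theorem}
\label{thm:main}
There is an absolute constant $K_0$ such that, for every $K\ge K_0$ and every $\mu\in\mathbb R$,
\[
\frac1N\log Z\ \longrightarrow\ \phi(\mu):=\min_{0<m\le1}\ \min_P\ \Phi(m,P)\qquad\text{in probability.}
\]
If $\mu\le(1-\eps/4)L$, then $\phi(\mu)=\phi_\RS(\mu)$. Otherwise let
\[
I=\{m\in(0,1]:\ |m\mu/L-1|\le\eps/2\}.
\]
For each $m\in I$, equation (\ref{eq:fp}) has exactly one solution $P_m$ with $\E(1-x_1)^{m/2}\le e^{-\theta}$. The function $\psi(m)=m\Phi(m,P_m)$ is convex and continuously differentiable. In terms of the complexity $\Sigma(m)=\psi(m)-m\psi'(m)$,
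\[
\phi(\mu)=\Phi(m_*,P_{m_*}),\qquad m_*=\max\{m\in I:\ \Sigma(m)\ge0\},
\]
and either $m_*=1$ or $\Sigma(m_*)=0$.
\end{theorem}

The clusters in the next statement are defined in Section~\ref{sec:clusters}. Distinct clusters lie at Hamming distance at least $\ell$ from each other.

\begin{theorem}
\label{thm:cond}
Let $K\ge K_0$.
\begin{enumerate}
\item[(i)] The function $\phi$ is continuously differentiable. For every $0<\rho<\rho_s$, the number $\mathcal N(\rho)$ of packings with $\lfloor\rho N\rfloor$ particles satisfies
\[
\frac1N\log\mathcal N(\rho)\ \longrightarrow\ s(\rho):=\min_\mu\,[\phi(\mu)-\mu\rho]\qquad\text{in probability.}
\]
\item[(ii)] We have $\mu_c>(1-\eps/4)L$, and $m_*<1$ if and only if $\mu>\mu_c$. For $\mu>\mu_c$ and any $\delta>0$, with high probability at most $e^{\delta N}$ clusters carry all but an exponentially small part of the Gibbs measure.
\end{enumerate}
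\end{theorem}

Since $\phi_\RS=\Phi(1,\delta_\pi)$, Lemma~\ref{lem:RS} and (\ref{eq:upper}) prove Theorem~\ref{thm:main} for $\mu\le(1-\eps/4)L$. From now on $\mu>(1-\eps/4)L$ and $m\in I$. We write
\[
y=m\mu=\gamma L,\qquad\text{so that}\quad |\gamma-1|\le\eps/2\quad\text{and}\quad K^{0.99}\le e^y\le K^{1.01}.
\]

\section{Clusters and frozen vertices}
\label{sec:clusters}

We need graphs with a few unmatched half-edges. In the ensemble $\G(N,k)$ we choose an ordered list of $k$ distinct half-edges uniformly, call them \emph{cavities}, and match the other half-edges uniformly. Here $k$ is bounded and $KN-k$ is even. The vertices carrying the cavities are denoted $v_1,\dots,v_k$.

\subsection{Definition of the clusters}
\label{sec:def}

Dense packings are either close or far apart, as shown in \cite{CE,GS}. We use this phenomenon in the following form. A packing $\sigma$ is \emph{rigid with margin $t$} if
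\begin{itemize}
\item[(R1)] $\big||\sigma|-2\ell\big|\le\eps\ell-t$;
\item[(R2)] for every $A\subset\sigma$ with $|A|\ge1.2\ell-t$, at most $\eps\ell-t$ vertices outside $\sigma$ have no neighbor in $A$.
\end{itemize}
We say \emph{rigid} when $t=0$ and \emph{firmly rigid} when $t=\sqrt N$. A \emph{cluster} is a set
\[
C(\sigma)=\{\tau\text{ packing}:\ |\tau|\ge1.9\ell,\ |\tau\cap\sigma|\ge1.2\ell\}
\]
with $\sigma$ rigid, and $\sigma$ is called a \emph{center} of it. Let $Z_C=\sum_{\tau\in C}\lambda^{|\tau|}$, and let $\av\cdot_C$ be the Gibbs measure conditioned on $C$. Three facts follow from the definition.

\begin{itemize}
\item[(C1)] If a packing $\tau$ has $|\tau\cap\sigma|\ge1.2\ell$, then $\tau\setminus\sigma$ lies in a set of at most $\eps\ell$ vertices determined by $\tau\cap\sigma$. So there are at most $2^{2.1\ell}$ such packings, all of size at most $(2+2\eps)\ell$. Every $\tau\in C(\sigma)$ has $|\sigma\setminus\tau|\le0.11\ell$. Any two members of a cluster therefore share at least $1.7\ell$ vertices.

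\item[(C2)] Members of distinct clusters share fewer than $1.3\ell$ vertices. Indeed, if $\tau\in C(\sigma)$ shares $1.3\ell$ vertices with a member of $C(\sigma')$, then $\tau\in C(\sigma')$ by (C1). Every member of $C(\sigma)$ shares $1.7\ell$ vertices with $\tau$, so it also belongs to $C(\sigma')$. By symmetry the clusters coincide. In particular, every rigid member of a cluster is a center of it.

\item[(C3)] Among the packings in (C1), those with $|\tau|\le|\sigma|-\eps\ell$ have total weight at most $2^{2.1\ell}\lambda^{|\sigma|-\eps\ell}\le e^{-\ell}Z_{C(\sigma)}$. All the others belong to $C(\sigma)$ and satisfy $|\sigma\setminus\tau|\le2\eps\ell$.
\end{itemize}

Call two graphs \emph{nearby} if they agree after deleting a bounded set $X$ of vertices, some of which may belong to only one of them. Clusters of nearby graphs \emph{correspond} if they have a common member. By (C1) and (C2) this is a partial bijection. If $\sigma$ is firmly rigid in one graph, then $\sigma\setminus X$ is rigid in both, so $C(\sigma)$ has a corresponding cluster.

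By (C3), up to an exponentially small relative error, both partition functions are then sums over all packings with $|\tau\cap(\sigma\setminus X)|\ge1.5\ell$. This constraint does not involve the spins in $X$. \emph{The usual identities for adding or deleting vertices and edges therefore hold within corresponding clusters, up to exponentially small errors.} We use this without further comment. In particular, the two partition functions have a bounded ratio, and $X$ is empty with probability bounded away from zero.

\subsection{The weighted number of clusters}

For $r\in\{1,2\}$, let $\bC=(C_1,\dots,C_r)$ range over the $r$-tuples of distinct clusters of $G\sim\G(N,k)$. Define
\begin{equation}
\omega(G,\bC)=\prod_{a=1}^rZ_{C_a}^m,\qquad
A_r(N,k)=\E\sum_\bC\omega,\qquad
\Q_{N,k}[f]=\frac{\E\sum_\bC\omega f}{A_r(N,k)} .
\end{equation}
Thus $\Q_{N,k}$ is a probability measure on pairs $(G,\bC)$. Our aim is to compute $A_1$ and $A_2$ to exponential accuracy. We begin with rough estimates.

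Call $G$ \emph{sparse} if every set of at most $10\ell$ vertices spans at most $K\ell/L$ edges. Call $(G,\bC)$ \emph{typical} if $G$ is sparse and the clusters have firmly rigid centers $\sigma_a$, with $|\sigma_1\cap\sigma_2|\le\eps\ell$ when $r=2$.

\begin{lemma}
\label{lem:rough}
We have
\begin{equation}
\label{eq:rough}
\log A_r(N,k)=\Big(\frac{r(1+\gamma)^2}2+o_K(1)\Big)L\ell .
\end{equation}
The atypical pairs contribute at most $e^{-\ell}A_r(N',k')$ to $A_r(N,k)$, for any bounded $N'-N$ and $k'$.
\end{lemma}

\begin{proof}
Fix a set $U$ of at most $10\ell$ vertices. Reveal the cavities, and then reveal the partners of the free half-edges of $U$, vertex by vertex. Each partner lies in $U$ with conditional probability at most $20L/K$. So $U$ spans more than $t=K\ell/L$ edges with probability at most $(200eL^2/K)^t$. There are $e^{O(L\ell)}$ sets $U$. Hence $G$ is sparse except with probability $e^{-K\ell/2}$.

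Next let $\mathcal F$ be a set of pairs of distinct vertices of $U$. We claim that
\begin{equation}
\label{eq:forbid}
\mathbb P(\text{no pair in $\mathcal F$ is an edge})=\exp\big(-K|\mathcal F|/N+o_K(1)L\ell\big),
\end{equation}
and that the same holds if loops in $U$ are also forbidden. Let $f_v$ count the later vertices $u$ with $uv\in\mathcal F$. A step at $v$ creates a forbidden edge or a loop with conditional probability at most $(1+o_K(1))(f_v+1)/N$, provided no earlier step did. This gives the lower bound. If $U$ spans at most $t$ edges, then at most $2t+k$ of its half-edges are skipped, and each step at $v$ creates a forbidden edge with conditional probability at least $(Kf_v-2t-k)/(KN)$. These probabilities sum to at least $K|\mathcal F|/N-O(\ell)$, which gives the upper bound.

Represent each $C_a$ by a largest member $\sigma_a$, of size $\alpha_a\ell$. By (C1), $Z_{C_a}^m=\exp(\gamma\alpha_aL\ell+O(\ell))$. Let $|\sigma_1\cap\sigma_2|=z\ell$, so that $z\le1.3$, and put $z=0$ if $r=1$. We measure exponents in units of $L\ell$, up to $o_K(1)$. The choice of the sets contributes $\sum_a\alpha_a-z$. By (\ref{eq:forbid}), their being packings contributes $-(\sum_a\alpha_a^2-z^2)/2$. The total exponent is
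\begin{equation}
\label{eq:exponent}
\frac{r(1+\gamma)^2}2-\frac12\sum_a(\alpha_a-1-\gamma)^2-z+\frac{z^2}2 .
\end{equation}
Since $-z+z^2/2\le-0.35z$, the upper bound in (\ref{eq:rough}) follows.

A violation of (R1) with margin $\sqrt N$ lowers the exponent by $\eps^2/8$, and $z>\eps$ lowers it by $0.35\eps$. Suppose that $z\le\eps$ and that $\sigma_1$ violates (R2) with margin $\sqrt N$. Then there are $A\subset\sigma_1$ with $|A|\ge(1.2-o(1))\ell$ and a set $B$ outside $\sigma_1$ of size $(\eps-o(1))\ell$, with no edge between them. Choosing $A$ and $B$ adds $\eps$ to the exponent. The new forbidden pairs between $A\setminus\sigma_2$ and $B$ subtract at least $(1.2-\eps)\eps$. The net loss is at least $0.19\eps$. Finally, graphs that are not sparse contribute at most $e^{O(L\ell)-K\ell/2}$.

For the lower bound, take $r$ disjoint sets of size $\lfloor(1+\gamma)\ell\rfloor$. Given that they are packings, the last computation shows that they are rigid with probability $1-o(1)$. They then lie in distinct clusters, and each tuple of clusters arises at most $e^{O(\ell)}$ times. So the maximum of (\ref{eq:exponent}) is attained. This proves (\ref{eq:rough}), and the losses above prove the second assertion.
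\end{proof}

The next lemma lets us modify a graph under $\Q$. Quantities that involve corresponding clusters are always evaluated on typical pairs only.

\begin{lemma}
\label{lem:surgery}
(a) Suppose that an operation, possibly randomized, is defined on an event $\mathcal E$ of probability $1-o(1)$ in $\G(N,k)$. Suppose that it turns $G$ into a nearby graph $H$ which, given $\mathcal E$, has law $\G(N',k')$ after relabeling. Let $\bC'$ correspond to $\bC$. Then $A_r(N',k')/A_r(N,k)$ is bounded, and for bounded $f$
\begin{equation}
\label{eq:surgery}
\Q_{N,k}\Big[\mathbf 1_{\mathcal E}\,\frac{\omega(H,\bC')}{\omega(G,\bC)}\,f(H,\bC')\Big]
=\frac{A_r(N',k')}{A_r(N,k)}\,\Q_{N',k'}[f]+o(1).
\end{equation}
(b) With $\Q_{N,k}$-probability $1-o(1)$, the balls of any fixed radius around $v_1,\dots,v_k$ and around boundedly many uniformly chosen vertices are disjoint trees.
\end{lemma}

\begin{proof}
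(a) After multiplication by $A_r(N,k)$, the left side is the expected sum of $\omega f$ over those tuples of $H$ that come from typical tuples of $G$. A missing tuple is either atypical in $H$, or corresponds to an atypical tuple of $G$ of comparable weight. Both kinds are negligible by Lemma~\ref{lem:rough}. Taking $f=1$ bounds the ratio.

(b) A \emph{pattern} specifies the cavities and $j$ further matched pairs, with $j$ bounded. Any two patterns with the same $j$ are related by a permutation of boundedly many half-edges. It maps the graphs containing one pattern bijectively to nearby graphs containing the other. So their $\Q$-probabilities agree up to a bounded factor and an exponentially small additive error. There are polynomially many patterns, and every graph contains the same number of them. Hence the $\Q$-probability of a pattern is at most a bounded multiple of its probability in $\G(N,k)$.

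The usual union bounds now apply. The expected number of short cycles is bounded. A short path between two cavities, or a short cycle near a cavity, has probability $O(1/N)$.
\end{proof}

\subsection{Frozen vertices}

Call a vertex $v$ \emph{frozen} for a measure $\av\cdot$ if $\av{1-\tau_v}^{m/2}\le0.01$. When $\mu$ is large, $m$ is small, and this is much stronger than being occupied with probability close to one.

\begin{lemma}
\label{lem:frozen}
Let $\sigma$ be a center of a cluster $C$, in any graph of maximum degree at most $K$. All but $0.01\ell$ vertices $v\in\sigma$ satisfy $\av{1-\tau_v}_C^{m/2}\le0.008$.
\end{lemma}

\begin{proof}
Suppose first that $\lambda\le K^{10}$, so that $m\ge0.09$. By (C3), $\av{|\sigma\setminus\tau|}_C\le3\eps\ell$. Hence all but $0.01\ell$ vertices of $\sigma$ have $\av{1-\tau_v}_C\le300\eps$, and $(300\eps)^{0.045}<0.008$.

For $\lambda>K^{10}$ we use a Peierls argument. For $D\subset\sigma$, let $\Gamma(D)$ be the set of vertices outside $\sigma$ with no neighbor in $\sigma\setminus D$. Let $D_0$ maximize $|\Gamma(D)|-|D|/2$ subject to $|D|\le0.7\ell$. The maximum is nonnegative, so (R2) gives $|D_0|\le2\eps\ell$. By maximality,
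\begin{equation}
\label{eq:core}
|\Gamma(D\cup D_0)\setminus\Gamma(D_0)|\le|D|/2\qquad\text{for }D\subset\sigma\setminus D_0,\ |D|\le0.11\ell .
\end{equation}
Fix $v\in\sigma\setminus D_0$ and $\tau\in C$ with $v\notin\tau$. Link two vertices when they have a common neighbor, and let $D$ be the linked component of $v$ in $\sigma\setminus(D_0\cup\tau)$. By (C1), $|D|\le0.11\ell$. A vertex of $\tau$ adjacent to $D$ has all its $\sigma$-neighbors in $D\cup D_0$, so it belongs to the set in (\ref{eq:core}).

Remove these vertices from $\tau$ and insert $D$. The result belongs to $C$ and has at least $|D|/2$ more particles. For given $D$ this map is at most $2^{|D|/2}$-to-one. There are at most $(eK^2)^j$ linked sets of size $j$ containing $v$. Therefore
\[
\av{1-\tau_v}_C\le\sum_{j\ge1}\big(eK^2\sqrt{2/\lambda}\big)^j\le\lambda^{-1/4},
\]
and $\lambda^{-m/8}=e^{-y/8}<0.008$.
\end{proof}

We will use the following consequence twice. Let $(G,\bC)$ be typical. Take at most three measures $\av\cdot_i$, each obtained from some $\av\cdot_{C_a}$ by conditioning a bounded set of vertices to be empty. Let $B$ consist of one of these measures, or of two that come from different clusters. Let $F$ be the set of vertices of $\bigcup_a\sigma_a$ that are frozen for some measure in $B$. Then
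\begin{equation}
\label{eq:edges}
\frac1{KN}\sum_{p\to q:\ p\in F}\Big(0.99-\sum_i\av{\tau_q}_i\Big)\ \ge\ 1.95\,|B|\,\frac LK ,
\end{equation}
where the sum runs over directed edges. Indeed, conditioning vertices to be empty amounts to deleting them, so Lemma~\ref{lem:frozen} and typicality give $|F|\ge1.98|B|\ell$. The sum has at least $K|F|-k$ terms. Sparseness, applied to $F\cup\tau$ for each $\tau$, bounds the total subtracted by $6K\ell/L$.

\section{Stability of the 1RSB solution}
\label{sec:stability}

\subsection{Type-I stability: two clusters decouple}

For $r=2$ a message is a pair $x=(x^1,x^2)$. The cavity equation for its law is (\ref{eq:fp}), with $R$ and $\hat x$ computed in each coordinate and with the weight $(1+R^1)^m(1+R^2)^m$. The variable in which this equation contracts is
\[
w_a=(1-x^a)^{m/2}\in[0,1],
\]
and in this subsection $P$ denotes the law of $w=(w_a)_{a\le r}$. Call $P$ \emph{admissible} if
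\begin{equation}
\label{eq:adm}
P\Big(\prod_{a\in B}w_a\Big)\le e^{-|B|\theta}\qquad\text{for every nonempty }B\subset\{1,\dots,r\}.
\end{equation}
For a smooth function $f$ on $[0,1]^2$, let $\|f\|$ be the largest of the sup norms of $f$, $\partial_1f$, $\partial_2f$ and $\partial_1\partial_2f$. On $[0,1]$ use $f$ and $f'$. Signed measures carry the dual norm.

\begin{proposition}
\label{prop:unique}
Let $r\in\{1,2\}$. If $P$ and $P'$ are admissible solutions with parameters $m,m'\in I$, then $\|P-P'\|\le c\,|m-m'|$, where $c=c(K,\mu)$. In particular, each $m$ has at most one admissible solution.
\end{proposition}

\begin{proof}
If $P$ is an admissible solution for $r=1$, then $P\otimes P$ is one for $r=2$. So it suffices to treat $r=2$.

\emph{One coordinate.} Let $W$ be the product of the $K-1$ incoming variables $w$. Put $\beta=2/m\ge2$, $u=e^{y/2}W$ and $\Lambda=(1+u^\beta)^{1/\beta}$. Then $R=u^\beta$, the outgoing variable is $1/\Lambda$, and its weight is $\Lambda^2$. Define
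\[
\mathcal Lf(W)=\Lambda^2f(1/\Lambda)=f(0)u^2+f(0)(\Lambda^2-u^2)+\Lambda^2\big(f(1/\Lambda)-f(0)\big).
\]
We have $d\Lambda/du=(u/\Lambda)^{\beta-1}\in[0,1]$, and hence
\begin{gather*}
\Big|\frac d{du}(\Lambda^2-u^2)\Big|=2u\big(1-(u/\Lambda)^{\beta-2}\big)\le\frac{2u}{1+u^\beta}\le2,\\
\Big|\frac d{du}\,\Lambda^2\big(f(1/\Lambda)-f(0)\big)\Big|\le3\|f'\|_\infty .
\end{gather*}
Since $\mathcal Lf(0)=f(1)$, it follows that
\begin{equation}
\label{eq:onecoord}
\mathcal Lf(W)=f(1)+f(0)e^yW^2+S(W),\qquad S(0)=0,\quad |S'|\le5e^{y/2}\|f\| .
\end{equation}
In particular $|(\mathcal Lf)'|\le7e^y\|f\|$.

\emph{Two coordinates.} Let $\|f\|\le1$, and apply $\mathcal L$ in both variables. The resulting function has mixed derivative at most $49e^{2y}$, and (\ref{eq:onecoord}) describes it on the two axes. So it equals
\[
f(1,1)+f(0,1)e^yW_1^2+f(1,0)e^yW_2^2+S_1(W_1)+S_2(W_2)+S_{12}(W_1,W_2).
\]
Here $S_a(0)=0$ and $|S_a'|\le5e^{y/2}$, while $S_{12}$ vanishes on the axes and $|\partial_1\partial_2S_{12}|\le49e^{2y}$. Let $T_P(f)$ be the expectation of $S_1+S_2+S_{12}$ when the incoming messages have law $P$. The cavity equation becomes
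\begin{equation}
\label{eq:SP}
zP=\delta_{(1,1)}+\xi_1\delta_{(0,1)}+\xi_2\delta_{(1,0)}+T_P,\qquad
\xi_a=e^y(1-q_a)^{K-1},\quad q_a=P(1-w_a^2),
\end{equation}
with a normalization $z\ge1$. This is a survey propagation equation with a correction $T_P$.

Single out one incoming message, and let $(V_1,V_2)$ be the product of the other $K-2$. As a function of that message, $S_1+S_2+S_{12}$ has norm at most $5e^{y/2}(V_1+V_2)+49e^{2y}V_1V_2$. Replace $P$ by $P'$ one message at a time and use (\ref{eq:adm}). We obtain $\|T_P\|\le\kappa$ and $\|T_P-T_{P'}\|\le\kappa\|P-P'\|$, where
\[
\kappa=K\big(10e^{y/2-\theta(K-2)}+49e^{2y-2\theta(K-2)}\big)=O(K^{-0.39}).
\]
Also $\xi_a\le e^{y-\theta(K-1)}=O(K^{-0.89})$. Testing (\ref{eq:SP}) with $1-w_a^2$, which has norm $2$, gives $q_a\le\xi_a+2\kappa\le1/4$.

\emph{Comparison.} The function $\Lambda=(1+\lambda W^{2/m})^{m/2}$ has a bounded derivative in $m$, uniformly in $W\in[0,1]$. So $P'$ satisfies (\ref{eq:SP}) with the parameter $m$, and with its own $z',q_a',\xi_a'$, up to an error of norm $c_1|m-m'|$. Put $\eta=\kappa\|P-P'\|+c_1|m-m'|$, and write $\Delta$ for an unprimed quantity minus the primed one. Testing the two equations with $1-w_a^2$ and with $1$ gives
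\[
|\Delta\xi_a-z'\Delta q_a|\le\tfrac14|\Delta z|+2\eta,\qquad
|\Delta z|\le|\Delta\xi_1|+|\Delta\xi_2|+\eta .
\]
Since $\xi_a$ decreases with $q_a$, the differences $\Delta\xi_a$ and $\Delta q_a$ have opposite signs. The first left-hand side is therefore at least $|\Delta\xi_a|$. Hence $|\Delta z|\le10\eta$ and $|\Delta\xi_a|\le4.5\eta$. Now (\ref{eq:SP}) yields $\|P-P'\|\le20\eta$, and the claim follows since $\kappa\le1/40$.
\end{proof}

\subsection{Type-II stability: a cluster does not split}

We now show that the cavity spins are asymptotically independent inside a cluster. The obstruction would be a long path along which two samples from the cluster disagree, which is the bug proliferation of \cite{RBMM,BKZZ}. Every neighbor of such a path must be empty in one of the samples. We first bound the cost of this.

For $J\subset\{1,\dots,k\}$, let $V_a(J)$ be the $\av\cdot_{C_a}$-probability that $v_j$ is empty for all $j\in J$. For a triple $\mathbf J=(J_1,J_2,J_3)$ put
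\[
f_{\mathbf J}=V_1(J_1)^{m/2}\,V_1(J_2)^{m/2}\,V_2(J_3)^m .
\]
When $r=1$, we take $J_3$ empty and omit the last factor.

\begin{lemma}
\label{lem:empty}
If $J_1\cap J_2=\emptyset$ and $J_3\subset J_1\cup J_2$, then for large $N$
\[
\Q_{N,k}[f_{\mathbf J}]\le e^{-\theta(|J_1|+|J_2|+|J_3|)} .
\]
\end{lemma}

\begin{proof}
We insert the indices one at a time. Let $j\notin J_1\cup J_2$. Let $\mathbf J'$ arise by adding $j$ to the sets $J_i$ with $i\in B$, where $B$ is $\{1\}$, $\{2\}$, $\{1,3\}$ or $\{2,3\}$. It suffices to show that $\Q[f_{\mathbf J'}]\le(1-|B|\theta)\,\Q[f_{\mathbf J}]$.

Write $\omega f_{\mathbf J}=\prod_iZ_i^{e_i}$ with $(e_1,e_2,e_3)=(m/2,m/2,m)$. Here $Z_i$ is the partition function of the relevant cluster with the vertices indexed by $J_i$ empty. Let $\av\cdot_i$ be the associated measure.

Let $h$ be a matched half-edge at a vertex $p$, with its partner at $q$. Form $G^h$ by matching this partner to the $j$th cavity, and making $h$ the new $j$th cavity. This operation is an involution on pairs (graph, matched half-edge). So if $h$ is uniform, $G^h$ again has law $\G(N,k)$.

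Let $(G,\bC)$ be typical, and mark quantities of $G^h$ with a tilde. The new edge has no effect when $q$ is empty, and the deleted edge has no effect when $p$ is empty. Thus, up to factors $1+o(1)$,
\[
\tilde Z_i\ge Z_i\av{1-\tau_q}_i,\qquad \tilde Z_i(p\text{ empty})\le Z_i\av{1-\tau_p}_i .
\]
If $p$ is frozen for some $\av\cdot_i$ with $i\in B$, we obtain
\begin{align*}
\tilde\omega\,(\tilde f_{\mathbf J}-\tilde f_{\mathbf J'})
&=\prod_{i\notin B}\tilde Z_i^{e_i}\Big[\prod_{i\in B}\tilde Z_i^{e_i}-\prod_{i\in B}\tilde Z_i(p\text{ empty})^{e_i}\Big]\\
&\ge\omega f_{\mathbf J}\Big[\prod_i\av{1-\tau_q}_i^{e_i}-\prod_{i\in B}\av{1-\tau_p}_i^{e_i}-o(1)\Big]\\
&\ge\omega f_{\mathbf J}\Big[0.99-\sum_i\av{\tau_q}_i-o(1)\Big].
\end{align*}
For all other $h$, and for all other tuples of $G^h$, the left side is nonnegative. Average over $h$, sum over the tuples and apply (\ref{eq:edges}). This gives
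\[
\Q[f_{\mathbf J}-f_{\mathbf J'}]\ge1.95\,|B|\,\frac LK\,\Q[f_{\mathbf J}]-o(1).
\]
Since $\Q[f_{\mathbf J}]$ is bounded away from zero and $\theta=1.9L/K$, the claim follows.
\end{proof}

\begin{proposition}
\label{prop:pure}
Fix $k$ and $a\le r$. Under $\av\cdot_{C_a}$, the total variation distance between the law of $(\tau_{v_1},\dots,\tau_{v_k})$ and the product of its marginals tends to zero in $\Q_{N,k}$-probability.
\end{proposition}

\begin{proof}
By symmetry it suffices to take $a=1$ and to bound the covariance of $\tau_{v_1}$ with a function $g(\tau_{v_2},\dots,\tau_{v_k})\in[0,1]$. This covariance is the mean of $(\tau_{v_1}-\tau'_{v_1})g(\tau)$, where $\tau$ and $\tau'$ are independent samples from $\av\cdot_{C_1}$.

We use disagreement percolation \cite{BS}. Exchange $\tau$ and $\tau'$ on the connected component of $v_1$ in $\tau\triangle\tau'$. The result is a pair of packings with the same total weight and the same intersection. By (C3), $\tau\cap\tau'\in C_1$ with probability $1-o(1)$, and then both new packings lie in $C_1$. If the component contains none of $v_2,\dots,v_k$, the exchange reverses the sign of $(\tau_{v_1}-\tau'_{v_1})g(\tau)$. So up to $o(1)$, the absolute covariance is at most the probability that the component reaches another cavity.

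Fix an integer $n$. By Lemma~\ref{lem:surgery}(b), it suffices to bound the probability that $\tau\triangle\tau'$ contains a path of $2n$ vertices from $v_1$ which spans no further edge and carries no other cavity. Encode such a path by its successive choices of a half-edge. There are at most $K^{2n}$ codes.

Fix a code, and let $\mathcal E$ be the event that it describes a path of this kind in $G$. Delete the path, and turn the half-edges attached to it into new cavities. Given $\mathcal E$, the resulting graph $H$ has law $\G(N-2n,k')$ for a fixed $k'$, so Lemma~\ref{lem:surgery}(a) applies. Deleting vertices lowers partition functions. Taking $f=1$ in (\ref{eq:surgery}) therefore gives
\begin{equation}
\label{eq:ratio}
A_r(N-2n,k')\le(1+o(1))A_r(N,k).
\end{equation}

For a set $U$ of path vertices, let $J(U)$ index the new cavities that were attached to $U$. Then $|J(U)|\ge(K-2)|U|$. Let $J_1$ and $J_2$ be these index sets for the odd and the even vertices. Let $Y_1$ and $Y_2$ be the weights of the packings in $C_1$ that contain all odd, respectively all even, vertices. Up to negligible errors, $Y_i=\lambda^nZ_{C_1'}V_1(J_i)$, where $V_a$ now refers to $H$. The samples alternate along a path in $\tau\triangle\tau'$, so the probability that our path lies in $\tau\triangle\tau'$ is
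\[
\frac{2Y_1Y_2}{Z_{C_1}^2}\le2\Big(\frac{Y_1Y_2}{Z_{C_1}^2}\Big)^{m/2}
=2e^{yn}\,\frac{Z_{C_1'}^m}{Z_{C_1}^m}\,V_1(J_1)^{m/2}V_1(J_2)^{m/2}+o(1).
\]
If $r=2$, split $Z_{C_2}$ according to the set $U$ of occupied path vertices. Since $t\mapsto t^m$ is subadditive,
\[
1\le(1+o(1))\,\frac{Z_{C_2'}^m}{Z_{C_2}^m}\sum_Ue^{y|U|}V_2(J(U))^m .
\]
Multiply these bounds, and apply (\ref{eq:surgery}), (\ref{eq:ratio}) and Lemma~\ref{lem:empty}. Summed over the codes, the $\Q$-average of the probability is at most
\[
2K^{2n}e^{yn}\sum_Ue^{y|U|}e^{-\theta(K-2)(2n+|U|)}+o(1)
\le2\big(2Ke^{y/2-\theta(K-2)}\big)^{2n}+o(1),
\]
where we used $y\le\theta(K-2)$. The quantity in parentheses is $O(K^{-0.39})$. Let $N\to\infty$ and then $n\to\infty$.
\end{proof}

\section{The complexity and the condensation phase transition}
\label{sec:complexity}

\subsection{First and second moments}

We compute $A_r$ from its increments in $N$, in the manner of \cite{ASS}.

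\begin{proposition}
\label{prop:moments}
For every $m\in I$, equation (\ref{eq:fp}) has an admissible solution $P_m$, and
\[
\lim_{N\to\infty}\frac1N\log A_r(N,0)=r\,m\,\Phi(m,P_m)=r\psi(m),\qquad r=1,2 .
\]
\end{proposition}

\begin{proof}
Draw $(G,\bC)$ from $\Q_{N,0}$. For a directed edge $e$, record the occupation probabilities of its two ends in the $r$ corresponding clusters of $G-e$. Let $\nu_E$ be the law of this record for a uniform $e$. For a vertex $v$, record the occupation probabilities of its $K$ neighbors in the corresponding clusters of $G-v$. Let $\nu_V$ be the law of this record for a uniform loopless $v$ with uniformly ordered half-edges.

All these probabilities are at most $\lambda/(1+\lambda)+o(1)$. By compactness, every sequence of values of $N$ has a subsequence along which the random pair $(\nu_E,\nu_V)$ converges in law. We identify the limit in three steps. Let $\omega_E$ and $\omega_V$ be the products of $\zeta_E^m$ and of $\zeta_V^m$ over the $r$ coordinates. Put $\hat\nu_E=\nu_E/\omega_E$ and $\hat\nu_V=\nu_V/\omega_V$.

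\emph{Step 1: product form.} Cut $i$ independent uniform directed edges, and delete $j$ independent uniform vertices. Outside an event of probability $o(1)$, both under the uniform law and under $\Q$, the chosen objects are far apart and have no loops. The result $H$ then has law $\G(N-j,k)$ with $k=2i+Kj$. Let $x_1,\dots,x_k\in[0,1)^r$ be the occupation probabilities at its cavities.

Proposition~\ref{prop:pure} applies to $H$, by Lemma~\ref{lem:surgery}(a). Hence, up to errors that vanish in probability, restoring an edge or a vertex multiplies $\omega$ by the factor $\omega_E$ or $\omega_V$ of its own cavities. It also leaves the marginals at the other cavities unchanged. So the records of the chosen edges and vertices are asymptotically $x_1,\dots,x_k$. For continuous $f$, (\ref{eq:surgery}) becomes
\begin{equation}
\label{eq:exch}
\Q_{N,0}\big[(\hat\nu_E^{\otimes i}\otimes\hat\nu_V^{\otimes j})(f)\big]
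=\frac{A_r(N-j,k)}{A_r(N,0)}\,\Q_{N-j,k}[f(x_1,\dots,x_k)]+o(1).
\end{equation}
The main term on the right is invariant under permutations of the cavities.

Take $i=j=2$. Let $g$ be a continuous function of $K+2$ messages, and let $g'$ be obtained by permuting its arguments. Apply (\ref{eq:exch}) to $(g-g')\otimes(g-g')$. It shows that $(\hat\nu_E\otimes\hat\nu_V)(g-g')$ has second moment zero in the limit. Thus the limiting measure $\hat\nu_E\otimes\hat\nu_V$ is almost surely symmetric in its $K+2$ arguments. After normalization, its first argument is independent of the last $K$. By symmetry, each argument is independent of any $K$ others. So there is a law $P$, possibly random, with
\begin{equation}
\label{eq:product}
\nu_E=\frac{\omega_E\,P^{\otimes2}}{z_E},\qquad \nu_V=\frac{\omega_V\,P^{\otimes K}}{z_V},\qquad
z_E=P^{\otimes2}(\omega_E),\quad z_V=P^{\otimes K}(\omega_V).
\end{equation}

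\emph{Step 2: the cavity equation.} The last half-edge of a uniform, uniformly ordered vertex gives a uniform directed edge. Restore the vertex with its first $K-1$ edges and use Proposition~\ref{prop:pure}. In the limit, $\nu_E$ is thus the image of $\nu_V$ under $(x_1,\dots,x_K)\mapsto(\hat x,x_K)$. Insert (\ref{eq:product}) and (\ref{eq:factor}), and divide by $\omega_E$. This shows that $P$ solves the cavity equation.

\emph{Step 3: admissibility.} For nonempty $B\subset\{1,\dots,r\}$ let $g(x)=1-\prod_{a\in B}(1-x^a)^{m/2}$. Since $z_E\ge P\big(\prod_a(1-x^a)^m\big)$, (\ref{eq:product}) gives
\[
P(g)\ge\int g(x_1)\prod_{a=1}^r\Big(\frac{1-x_2^a}{1-x_1^ax_2^a}\Big)^m\,d\nu_E .
\]
Evaluate the integrand on a uniform directed edge $p\to q$ of $G$. By Proposition~\ref{prop:pure}, the fraction equals $\av{1-\tau_q}_{C_a}+o(1)$, and $1-x_1^a\le\av{1-\tau_p}_{C_a}+o(1)$. The integrand is nonnegative. If $p$ is frozen for some $C_a$ with $a\in B$, it is at least $0.99-\sum_a\av{\tau_q}_{C_a}-o(1)$. So (\ref{eq:edges}) gives $P(g)\ge1.95|B|L/K$ almost surely, which implies (\ref{eq:adm}).

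The case $r=1$ shows that $P_m$ exists. By Proposition~\ref{prop:unique}, every subsequential limit has $P=P_m^{\otimes r}$. Hence $z_E=(\E\zeta_E^m)^r$ and $z_V=(\E\zeta_V^m)^r$, with expectations under $P_m$. Finally take $f=1$ in (\ref{eq:exch}), first with $(i,j)=(K,0)$ at size $N$, and then with $(i,j)=(0,2)$ at size $N+2$:
\[
\frac{A_r(N,2K)}{A_r(N,0)}\to z_E^{-K},\qquad \frac{A_r(N,2K)}{A_r(N+2,0)}\to z_V^{-2}.
\]
Thus $A_r(N+2,0)/A_r(N,0)\to z_V^2z_E^{-K}=e^{2r\psi(m)}$. Summing the logarithms of these ratios proves the claim.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Propositions~\ref{prop:unique} and~\ref{prop:moments} give the existence and uniqueness of $P_m$. By (\ref{eq:fp}), its support is a compact subset of $(0,\lambda/(1+\lambda)]$. The clusters do not depend on $m$, so $\log A_1(N,0)$ is convex in $m$, and so is $\psi$.

\emph{Differentiability.} On $[0,\lambda/(1+\lambda)]$, the kernels $\zeta_V^m$ and $\zeta_E^m$ and the change of variables between $x$ and $w$ are smooth, jointly with $m$. By Proposition~\ref{prop:unique}, the law $P_m$ of $x$ is therefore Lipschitz in $m$, in the norm dual to $C^1$. By (\ref{eq:fp}) and (\ref{eq:factor}),
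\[
\frac{\E[\zeta_V^m\mid x_K=x]}{\E\zeta_V^m}=\frac{\E[\zeta_E^m\mid x_2=x]}{\E\zeta_E^m}\qquad\text{for every }x .
\]
So the first variation of $\Phi(m,\cdot)$ vanishes at $P_m$. The remaining terms of its expansion contain $P_{m'}-P_m$ at least twice, whence $\Phi(m,P_{m'})-\Phi(m,P_m)=O(|m-m'|^2)$. It follows that $\psi$ has the continuous derivative
\begin{equation}
\psi'(m)=\frac{\E[\zeta_V^m\log\zeta_V]}{\E\zeta_V^m}-\frac K2\,\frac{\E[\zeta_E^m\log\zeta_E]}{\E\zeta_E^m}.
\end{equation}

\emph{The choice of $m$.} The complexity $\Sigma$ is continuous and nonincreasing, and $(\psi/m)'=-\Sigma/m^2$. By (\ref{eq:rough}),
\[
\frac{\psi(m)}m=\frac{\mu L}K\Big(2+\frac{(1-\gamma)^2}{2\gamma}+o_K(1)\Big).
\]
The value $\gamma=1-\eps/4$ occurs in $I$, and it gives a smaller result than $\gamma=1\pm\eps/2$. So the largest minimizer of $\psi(m)/m$ is either an interior point of $I$ or the right endpoint $m=1$. This minimizer is therefore $m_*$, and either $\Sigma(m_*)=0$ or $m_*=1$. In both cases
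\begin{equation}
\label{eq:star}
\Sigma(m_*)+\psi'(m_*)=\psi(m_*)/m_* .
\end{equation}

\emph{The lower bound.} Take $m<m_*$ in the interior of $I$, so that $\Sigma(m)\ge0$. Fix $\delta>0$, and let $M$ count the clusters with $|N^{-1}\log Z_C-\psi'(m)|\le\delta$. Since $\psi$ is differentiable at $m$, Chernoff's bound shows that these clusters contribute a fraction $1-o(1)$ of $A_1(N,0)$. Proposition~\ref{prop:moments} then gives
\[
\E M\ge e^{N(\Sigma(m)-\delta-o(1))},\qquad \E[M(M-1)]\le e^{2N(\Sigma(m)+\delta+o(1))}.
\]
Since $\Sigma(m)\ge0$, we get $\E M^2\le e^{N(4\delta+o(1))}(\E M)^2$. By the Paley--Zygmund inequality, $M\ge\E M/2$ with probability at least $e^{-5\delta N}$. Clusters are disjoint, so on this event
\[
N^{-1}\log Z\ge\Sigma(m)+\psi'(m)-3\delta .
\]
Compare this with (\ref{eq:conc}) and let $\delta\to0$. We obtain $\liminf N^{-1}\E\log Z\ge\Sigma(m)+\psi'(m)$. Now let $m\uparrow m_*$. By (\ref{eq:star}) and (\ref{eq:upper}),
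\[
\Phi(m_*,P_{m_*})\le\liminf N^{-1}\E\log Z\le\limsup N^{-1}\E\log Z\le\inf_{m,P}\Phi(m,P).
\]
All four quantities are thus equal, and (\ref{eq:conc}) gives convergence in probability. \qed

\subsection{The entropy and the condensed phase}

\begin{proof}[Proof of Theorem~\ref{thm:cond}]
(i) The function $\phi$ is convex. If we fix a minimizing pair $(m,P)$ at one value of $\mu$ and then vary $\mu$ in $\Phi(m,P)$, we obtain a smooth function that touches $\phi$ from above. So $\phi$ is differentiable, and hence $C^1$. By Chernoff's bound, with high probability the density under the Gibbs measure is exponentially concentrated at $\phi'(\mu)$. Also $0\le\phi\le\log(1+e^\mu)$ and $\phi(\mu)/\mu\to\rho_s$ as $\mu\to\infty$. Thus $\phi'\le\rho_s$, and $\phi'$ takes every value in $(0,\rho_s)$.

The upper bound on $\mathcal N(\rho)$ follows from $\mathcal N(\rho)\lambda^{\lfloor\rho N\rfloor}\le Z$. For the lower bound, take $\rho'\in(\rho,\rho_s)$ and $\mu$ with $\phi'(\mu)=\rho'$. With high probability there are at least $e^{Ns(\rho')-o(N)}$ packings of some size $j=\rho'N+o(N)$. Each contains a packing of size $\lfloor\rho N\rfloor$. Each packing of that size lies in at most $\binom N{j-\lfloor\rho N\rfloor}$ of them. Let $\rho'\downarrow\rho$, and use the continuity of the concave function $s$ on $(0,\rho_s)$.

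(ii) Recall from \cite{CWZ} that $\phi=\phi_\RS$ for $\mu\le\mu_c$ and $\phi<\phi_\RS$ for $\mu>\mu_c$. Lemma~\ref{lem:RS} and the first moment bound give
\begin{equation}
\label{eq:window}
(2-o_K(1))\frac LK\le\rho_\RS(\mu_c)=\phi'(\mu_c)\le\rho_s\le(2+o_K(1))\frac LK .
\end{equation}
Hence $\mu_c=(1+o_K(1))L$, and $1\in I$ whenever $(1-\eps/4)L<\mu\le\mu_c$.

When $1\in I$, taking $f(x)=x$ in (\ref{eq:fp}) shows that $P_1$ has mean $\pi$. Since $\Phi(1,P)$ depends only on the mean of $P$, we have $\psi(1)=\phi_\RS$. So $m_*=1$ implies $\mu\le\mu_c$. Conversely, let $m_*<1$. If $1\notin I$, then $\mu>\mu_c$ by the previous paragraph. If $1\in I$, then $\Sigma<0$ on $(m_*,1]$, so $\phi<\psi(1)$ and again $\mu>\mu_c$.

Let $\mu>\mu_c$. By (\ref{eq:window}), all but an exponentially small part of the Gibbs measure lies on packings of size $(2+o_K(1))\ell$. By the computation in Lemma~\ref{lem:rough}, the expected number of such packings that are not rigid is at most $\exp((o_K(1)-0.19\eps)L\ell)$. So with high probability all of them belong to clusters.

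We have $\psi(m_*)=m_*\phi$, so Markov's inequality gives $\sum_CZ_C^{m_*}\le e^{N(m_*\phi+o(1))}$ with high probability. The clusters with $Z_C\le e^{N(\phi-\delta/2)}$ then have total weight at most
\[
e^{N(1-m_*)(\phi-\delta/2)}\sum_CZ_C^{m_*}\le e^{N(\phi-(1-m_*)\delta/2+o(1))},
\]
which is exponentially smaller than $Z$. Since $Z=e^{N\phi+o(N)}$, there are at most $e^{\delta N}$ other clusters.
\end{proof}

\section{Conclusion}

For random regular graphs of large degree, the free energy of the hard-core model is replica symmetric up to $\mu_c$ and is given by the 1RSB solution of zero complexity at every larger $\mu$. No further step of symmetry breaking changes it, however dense the packing. This proves the prediction of \cite{BKZZ} at large degree, and it joins the replica symmetric phase of \cite{CWZ} to the densest packing of \cite{DSS,CH}.

Two questions are left open. Our constant $K_0$ is very large and we have not computed it, so the prediction at finite $\mu>\mu_c$ remains unproved for $20\le K<K_0$. We have also shown only that the number of dominant clusters is subexponential. A bounded number should already carry most of the measure, as is known for regular NAE-SAT \cite{NSS}.

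\end{document}
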